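\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\vspace{4pt}\noindent\textbf{Remark.}}{\qed\vspace{4pt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Jac}{\mathrm{Jac}}
\numberwithin{equation}{section}

\begin{document}
\title[Forms over two-dimensional henselian fields]{Rational connectedness and forms over two-dimensional henselian fields}
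\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $k((t,u))$ is a $C_{i+2}$ field when $k$ is the
function field of a complex variety of dimension $i$, or an
$i$-fold iterated Laurent series field over $\C$. For forms of a
given degree, we obtain an analogue in large characteristic. Along
the way, we show that the existence of a $k((t,u))$-point is
locally constant in smooth projective families of separably
rationally connected varieties.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about zeros of forms over $k((t,u))$, the fraction
field of the power series ring $k[[t,u]]$.

\bigskip

A field is called $C_i$ if every form of degree $d$ in more than
$d^i$ variables over it has a non-trivial zero. Lang \cite{La} and
Nagata \cite{Na} showed that this property passes to algebraic
extensions, and that $k(t)$ is $C_{i+1}$ if $k$ is $C_i$.
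Greenberg obtained the same conclusion for $k((t))$ from his
approximation theorem \cite{Gr}, of which we will use the
following case.

\begin{theorem}[Greenberg]\label{greenberg}
Let $E$ be a field. A scheme of finite type over $E[[z]]$ which has
a point modulo every power of $z$ has an $E[[z]]$-point.
\end{theorem}

It is an old question whether $k((t,u))$ is $C_{i+2}$ when $k$ is
$C_i$. The results in the literature that we know of concern
special forms. Diagonal forms can be treated by Weierstrass
preparation, as in the work of Choi, Dai, Lam and Reznick
\cite{CDLR}. Quadratic forms over two-dimensional henselian domains
were studied by Colliot-Th\'el\`ene, Ojanguren and Parimala
\cite{CTOP}, by Hu \cite{Hu}, and by Harbater, Hartmann and Krashen
\cite{HHK}. For $k=\C((z_1))\cdots((z_i))$, Izquierdo \cite{Iz}
obtained partial results in prime degree on the properties of Kato
and Kuzumaki, in which rational points are replaced by zero-cycles.

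We give a positive answer for the residue fields of complex
geometry. Say that a field has \textit{level $i$} if it is obtained
from an algebraically closed field in $i$ steps, each of the form
$E\mapsto E(z)$ or $E\mapsto E((z))$. Our main result (Theorem
\ref{main}) is that \textit{the fraction field of an excellent
henselian local domain of dimension two is $C_{i+2}$, if its
residue field is finite over a field of level $i$ and
characteristic zero}. This covers $\C(z_1,\ldots,z_i)((t,u))$ and
$\C((z_1))\cdots((z_i))((t,u))$. In particular, the completed local
ring of a normal complex $n$-fold at a point of codimension two has
a $C_n$ fraction field. We also prove a statement in the style of
Ax and Kochen \cite{AK}: if $k$ has level $i$ and characteristic
$p>p_0(d,i)$, then forms of degree $d$ in more than $d^{i+2}$
variables over $k((t,u))$ have a non-trivial zero. The forms may
have arbitrary singularities, and the exponent $i+2$ is optimal. We
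do not settle the question for an arbitrary $C_i$ field $k$, for
small characteristic, or for power series in three or more
variables.

\bigskip

By Weierstrass division, a form over $k[[t,u]]$ can be approximated
by forms over $k((u))(t)$, and these have zeros. The difficulty is
that the zeros may become more complicated as the approximation
improves, so that Hensel's lemma never applies. We show that the
complexity of the zeros does not matter if the varieties involved
move in a smooth projective family with separably rationally
connected fibers (Theorem \ref{closed}). The proof is an adaptation
of the smoothing of combs, as used by Koll\'ar, Miyaoka and Mori
\cite{KMM} and by Graber, Harris and Starr \cite{GHS}, to the
patching setting of Harbater and Hartmann \cite{HH}. The teeth come
from Koll\'ar's theorem on rational curves over large fields
\cite{Ko99}.

To deal with singular forms, we therefore need a rationally
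connected variety which maps to the given hypersurface and which
keeps its rational points when the coefficients are approximated.
Degenerate Fano varieties contain geometrically irreducible
subvarieties by Koll\'ar \cite{Ko07}, and even rationally connected
ones by Hogadi and Xu \cite{HX}. Graber, Harris, Mazur and Starr
\cite{GHMS} showed that a family with sections over all curves
contains a rationally connected subfamily. These results do not
provide points of the subfamily over function fields in several
variables. Our Theorem \ref{rc} does so, under a linear bound on
the degrees of the sections.

\bigskip

The paper is organized as follows. Section \ref{sec-lift} is
geometric. We define liftable families in Section \ref{sec-def} and
prove a specialization lemma in Section \ref{sec-cut}. We construct
a minimal liftable subfamily in Section \ref{sec-min}, and show in
Section \ref{sec-rc} that it is rationally connected. Section
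\ref{sec-deform}, which is independent of Section \ref{sec-lift},
contains the proof of Theorem \ref{closed}. The two are combined in
Section \ref{sec-forms}.

\subsection*{Notation}
We write $k^{alg}$ for an algebraic closure of a field $k$. A point
of a $k$-variety with coordinates in an extension of $k$ is
\textit{generic over $k$} if it lies in no proper closed subset
defined over $k$. We use \cite{Ko96} for the theory of free and
very free rational curves. Rationally connected varieties are
understood to be geometrically irreducible.

In Section \ref{sec-lift}, $t=(t_1,\ldots,t_r)$ is a tuple of
variables and $N=(N_1,\ldots,N_r)$ is a tuple of positive integers.
Divisibility of such tuples is meant coordinatewise. A non-zero
vector of polynomials in $F[t]$ has \textit{size $N$} if its degree
in $t_i$ is less than $N_i$ for all $i$. It defines a point of
projective space over $F(t)$. It is \textit{generic of size $N$
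over $k$} if all the coefficients allowed by this bound are
algebraically independent over $k$.

\section{Liftable families}\label{sec-lift}

\subsection{Definition and first properties}\label{sec-def}
A \textit{family} is a closed subset $\cX$ of $\PP^n\times\PP^m$,
defined over an algebraically closed field $k_0$. A \textit{lift}
of a point $g$ of $\PP^m$ is a point $x$ of $\PP^n$, over the same
field, such that $(x,g)\in\cX$.

\begin{definition}
Let $C$ be a positive integer. The family $\cX$ is
$(N,C)$-liftable if, for every algebraically closed field
$F\supset k_0$, every $g\in F[t]^{m+1}$ of size $N$ has a lift
$x\in F[t]^{n+1}$ of size $CN$. It is $r$-liftable if there is a
$C$ such that it is $(N,C)$-liftable for all $N\in\Z_{>0}^r$.
\end{definition}

The pairs $(x,g)$ of given sizes such that $x$ lifts $g$ form a
closed subset of a product of projective spaces. Hence it is enough
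to test $(N,C)$-liftability on a single $g$ which is generic over
$k_0$, or on all $g$ with coefficients in $k_0$. A liftable family
surjects onto $\PP^m$, and for $r=0$ this is the whole condition.

\begin{prop}\label{basic}
\begin{enumerate}
\item A family $\cX\subset\PP^n\times\PP^m$ defined by $q$ forms of
bidegree $(d,e)$ is $r$-liftable if $n+1>qd^r$.
\item If $\cX$ is $r$-liftable and $F$ has level $r$ over $k_0$,
then every point of $\PP^m(F)$ has a lift.
\end{enumerate}
\end{prop}
\begin{proof}
(1) This is the count of Tsen and Lang. The coefficients of $x$ are
$(n+1)C^r\prod N_i$ unknowns, subject to at most
$q(dC+e)^r\prod N_i$ homogeneous equations. For large $C$ there are
more unknowns than equations.

(2) We use induction on $r$, the case $r=0$ being clear. Let $F$ be
$E(z)$ or $E((z))$, with $E$ of level $r-1$. For $l\geq1$, consider
the pairs $(x,g)$ of vectors of polynomials in $z$ such that $g$
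has size $l$ and $x$ is a lift of size $Cl$. They form a family,
which is $(r-1)$-liftable since we can treat $z$ as the variable
$t_r$. By induction, every point of $\PP^m(E(z))$ has a lift. A
primitive vector $g\in E[[z]]^{m+1}$ is congruent to a polynomial
vector modulo any power of $z$. So the fiber of $\cX$ over $g$,
which is a projective $E[[z]]$-scheme, has points modulo all powers
of $z$, and Theorem \ref{greenberg} applies.
\end{proof}

In the rest of Section \ref{sec-lift}, all fields have
characteristic zero and $r\geq1$.

\subsection{Specialization to a smaller size}\label{sec-cut}
We denote by $J_lg$ the tuple of partial derivatives of $g$ of
order less than $l$, and by $\cA_l$ the affine space in which
$(t,J_lg)$ takes its values.

\begin{lemma}\label{cut}
Let $k_1\subset k_2\subset\Omega$ be algebraically closed fields,
with $k_2$ of transcendence degree at most $b$ over $k_1$. Let
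$s>b$, and put $N^+=(sN_1,N_2,\ldots,N_r)$ and
$C'=\lceil sC/(s-b)\rceil$. Let $g\in\Omega[t]^{m+1}$ be generic of
size $N^+$ over $k_1$, and let $x\in\Omega[t]^{n+1}$ have size
$CN^+$. Then there are algebraically closed fields
$k_1\subset k_2'\subset\Omega'$ and a $k_1$-place from $\Omega(t)$
to $\Omega'(t)$ such that the specialization $y\mapsto y'$ of points
of projective spaces has the following properties.
\begin{enumerate}
\item The point $g'$ is represented by a generic vector of size $N$
over $k'_2$, and $x'$ by a vector of size $C'N$.
\item If $y$ has transcendence degree at most $j$ over $k_2$, then
so does $y'$ over $k_2'$.
\item If $l\leq\min N_i$ and $y$ is algebraic over $k_2(t,J_lg)$,
then $y'$ is algebraic over $k_2'(t,J_lg')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda$ be transcendental over $\Omega$. For
$\alpha=1,\ldots,s$, let $g_\alpha$ be the truncation modulo
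$t_1^{N_1}$ of $g(\alpha+\lambda t_1,t_2,\ldots,t_r)$. By Hermite
interpolation, the coefficients of $g_1,\ldots,g_s$ are obtained
from those of $g$ by an invertible linear map over $k_1(\lambda)$.
Together with $\lambda$, they are therefore algebraically
independent over $k_1$. Extend the $\lambda$-adic valuation of
$k_1(g_1,\ldots,g_s)(\lambda)$ to a valuation $v$ on
$\Omega(\lambda)^{alg}$, with residue field $\Omega'$. The
coefficients of $\lambda^{N_1-1}g$ are integral. Hence
$g(\alpha+\lambda t_1,t_2,\ldots,t_r)$ is integral and reduces to
$g_\alpha$.

Put $k_3=k_2(\lambda)^{alg}$. As $v$ is non-trivial on $k_3$, its
residue field $k_2'$ has transcendence degree at most $b$ over
$k_1$. So at least $s-b$ of the $g_\alpha$ are generic over $k_2'$.

Let $x_\alpha$ be the reduction of a primitive scalar multiple of
$x(\alpha+\lambda t_1,t_2,\ldots,t_r)$. Choose a linear form $\phi$
over $k_1$ and a point $a\in k_1^{r-1}$ such that each
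$\phi(x_\alpha(t_1,a))$ is non-zero of degree $\deg_{t_1}x_\alpha$.
This degree is the number of roots of $\phi(x(t_1,a))$ in the disc
$v(t_1-\alpha)\geq v(\lambda)$. The $s$ discs are disjoint, so that
$$\sum_\alpha\deg_{t_1}x_\alpha<sCN_1.$$
The degrees in the other variables do not increase. We can thus
choose $\alpha$ such that $g_\alpha$ is generic over $k_2'$ and
$x_\alpha$ has size $C'N$.

Take the place defined by the Gauss extension of $v$ in the
variables $(t_1-\alpha)/\lambda,t_2,\ldots,t_r$. It satisfies (1).
For any extension $L$ of $k_3$, the transcendence degree of the
residue field of $L$ over $k_2'$ is at most that of $L$ over $k_3$.
Taking $L=k_3(y)$ gives (2). For (3), take $L=k_3(t,J_lg,y)$, which
has transcendence degree at most $\dim\cA_l$. Its residue field
contains $y'$ and $(t,J_lg')$, and the latter point is generic in
$\cA_l$ over $k_2'$.
\end{proof}

\begin{cor}\label{divide}
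If $N$ divides $N'$, then an $(N',C)$-liftable family is
$(N,C)$-liftable.
\end{cor}
\begin{proof}
Apply Lemma \ref{cut}(1) with $b=0$, to one variable at a time.
\end{proof}

\subsection{Minimal liftable families}\label{sec-min}
The next lemma is a form of the chain argument of Campana \cite{Ca}
and Koll\'ar, Miyaoka and Mori \cite{KMM}.

\begin{lemma}\label{chain}
Let $k_1\subset\Omega$ be algebraically closed fields, and let
$c\in\PP^M(\Omega(t))$ be given by polynomials of total degree at
most $e$. Let $V$ be the closure of $c$ over $k_1$, and assume that
$j=\dim V\geq1$. If $\deg V>(je)^j$ then, after enlarging $\Omega$,
there is an algebraically closed field $k_2\subset\Omega$, of
transcendence degree $j$ over $k_1$, over which $c$ has
transcendence degree less than $j$.
\end{lemma}
\begin{proof}
We take $\Omega$ to be a universal domain. Let $\widetilde V$ be a
resolution of $V$, let $H$ be the pullback of $\cO(1)$, and let
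$y\in\widetilde V(\Omega)$ be generic over $k_1$. Put
$k_2=k_1(y)^{alg}$. Every rational curve through a generic point is
free \cite[II.3.11]{Ko96}. Let $d_i$ be the largest transcendence
degree of $f(\infty)$ over $k_2$, for morphisms
$f:\PP^1\to\widetilde V$ of $H$-degree at most $ie$ with $f(0)=y$.

Suppose that $d_j=j$. Then a section of $lH$ which vanishes to
order greater than $lje$ at $y$ is zero. So
$h^0(lH)\leq\binom{lje+j}{j}$ for all $l$, and $\deg V\leq(je)^j$.
Hence $d_j<j$, and $d_i=d_{i+1}<j$ for some $i$.

Choose $f$ realizing $d_i$, and generic in its component of
$\Hom(\PP^1,\widetilde V;0\mapsto y)$. As $f$ is free, the point
$f(\infty)$ is generic over $k_1$. Let $S$ be its closure over
$k_2$. Let $a\in\Omega^r$ be generic over the coefficients of $c$
and over $k_1$. Moving $(y,f)$ by a $k_1$-automorphism of $\Omega$,
we may assume that $f(\infty)=c(a)$. Let $a'\in\Omega^r$ be generic
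over all these data. The line through $a$ and $a'$ is mapped by $c$
to a free curve of degree at most $e$. Its union with $f$ can be
smoothed keeping $y$ fixed \cite[II.7.6]{Ko96}. The smoothings lie
in a component of $\Hom(\PP^1,\widetilde V;0\mapsto y)$, whose
curves sweep out an irreducible $k_2$-variety of dimension at most
$d_{i+1}$. The closure of this variety contains $c(a)$ and $c(a')$.
It therefore contains $S$, and equals $S$ because $d_i=d_{i+1}$.
Thus $c(a')\in S$, which proves the lemma.
\end{proof}

\begin{prop}\label{minimal}
Let $\cX$ be an $r$-liftable family over $k_0$, with $m\geq1$.
There are an irreducible closed subset $\cY\subset\cX$ over $k_0$,
an integer $C$ and a size $N^0$ such that
\begin{enumerate}
\item the family $\cY$ is $(N,C)$-liftable for all $N$;
\item no closed subset of $\cX$ of dimension less than $\dim\cY$,
over any algebraically closed extension of $k_0$, is
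$(N^0,2C)$-liftable.
\end{enumerate}
\end{prop}
\begin{proof}
Let $j$ be the least integer for which there is a $C$ with the
following property: for every $N$, over some algebraically closed
extension of $k_0$, the family $\cX$ has an $(N,C)$-liftable closed
subset $V_N$ of dimension at most $j$. Then $j\geq m\geq1$. Fix
such a $C$. By minimality there is an $N^0$ such that no closed
subset of dimension less than $j$ is $(N^0,2C)$-liftable. We may
take the $V_N$ irreducible.

Put $N^+=(2jN^0_1,N^0_2,\ldots,N^0_r)$. We claim that, if $N^+$
divides $N$, then $V_N$ has dimension $j$, and its degree in the
Segre embedding is at most a number $D$ independent of $N$. Let
$V_N$ be defined over $k_1$, and let $g$ be generic of size $N^+$
over $k_1$. By Corollary \ref{divide}, it has a lift $x$ in $V_N$
of size $CN^+$. Suppose that $(x,g)$ has transcendence degree less
than $j$ over an extension of $k_1$ of transcendence degree at most
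$j$. Apply Lemma \ref{cut} with $b=j$ and $s=2j$. The closure of
$(x',g')$ over $k_2'$ is then an $(N^0,2C)$-liftable subset of
$\cX$ of dimension less than $j$, a contradiction. So $(x,g)$ is
generic in $V_N$, we have $\dim V_N=j$, and Lemma \ref{chain}
bounds $\deg V_N$ in terms of $j$, $C$ and $N^+$.

Consider the Chow variety of effective $j$-cycles on $\cX$ of
degree at most $D$. The cycles with $(N,C)$-liftable support form a
closed subset $\mathrm{Ch}_N$, defined over $k_0$. Indeed, the
pairs consisting of a cycle and a $g$ which has a lift of size $CN$
in it form a closed set, by properness. By the claim and Corollary
\ref{divide}, the sets $\mathrm{Ch}_N$ are non-empty and decrease
under divisibility. Hence they have a common $k_0$-point. One of
the components of this cycle is $((l!,\ldots,l!),C)$-liftable for
infinitely many $l$. We take it for $\cY$, and (1) follows from
Corollary \ref{divide}.
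\end{proof}

\subsection{Rational connectedness}\label{sec-rc}
As in \cite{GHMS}, we now exploit the rigidity of sections of a
family without rational curves.

\begin{prop}\label{minrc}
If $r\geq2$ and $\cY$ is as in Proposition \ref{minimal}, then the
generic fiber of a resolution of $\cY$ over $\PP^m$ is rationally
connected.
\end{prop}
\begin{proof}
Take the maximal rationally connected quotient of this fiber over
its field of constants \cite[IV.5]{Ko96}. It spreads out to a
dominant map $\rho:\cY\dashrightarrow\cZ$ of irreducible projective
varieties over $\PP^m$. By \cite[Cor.\,1.4]{GHS}, no rational curve
in a fiber of $\cZ\to\PP^m$ passes through a generic point of
$\cZ$. We have to show that $\cZ\to\PP^m$ is birational.

Suppose that $N^0$ divides $N$, that $g$ is generic of size $N$
over an algebraically closed field $k_1\supset k_0$, and that $x$
is a lift in $\cY$ of size $2CN$. The closure of $(x,g)$ over $k_1$
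is $(N^0,2C)$-liftable by Corollary \ref{divide}, so it is all of
$\cY$. Therefore
\begin{equation}\label{gen}
\sigma=\rho(x,g)\mbox{ is defined, and is generic in }\cZ
\mbox{ over }k_1.
\end{equation}

Put $j=\dim\cY$ and $l=2j+1$, write $\cA=\cA_l$ and $J=J_lg$, and
put $b=\dim\cA+j$. Fix a multiple $N$ of $N^0$ with all $N_i>l$,
and let $N^+=(2bN_1,N_2,\ldots,N_r)$.

\medskip

\textit{Claim $1$: if $g$ is generic of size $N^+$ over $k_0$ and
$x$ is a lift of size $CN^+$, then $\sigma$ is algebraic over
$k_2(t,J)$, for a field of constants $k_2$ of transcendence degree
at most $b$ over $k_0$.}

Let $a,a'$ be independent generic points of $\A^r$ over
$k_0$ and the coefficients of $g$ and $x$. Write
\begin{equation}\label{bern}
g=\sum_\beta G_\beta\prod_i(t_i-a_i)^{\beta_i}
(t_i-a_i')^{N_i^+-1-\beta_i},\qquad 0\leq\beta_i<N_i^+.
\end{equation}
The entries of the $G_\beta$ are algebraically independent over
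$k_0(a,a')$. Put $D=\sum(N_i^+-1)$. The field
$E=k_0(a,a',J(a),J(a'))$ is generated over $k_0(a,a')$ by the
$G_\beta$ with $|\beta|<l$ or $|\beta|>D-l$.

Use the coordinates $(t_i-a_i)/(t_i-a_i')$ on $(\PP^1)^r$. For
$\alpha=1,\ldots,l$, the curve $z\mapsto(z,\alpha z,z,\ldots,z)$
passes through $a$ at $z=0$ and through $a'$ at $z=\infty$. Its
image under $g$ is the curve in $\PP^m$ given by
$$h_\alpha(z)=\sum_\beta\alpha^{\beta_2}G_\beta z^{|\beta|}.$$
In each degree $|\beta|$ between $l$ and $D-l$, the exponent
$\beta_2$ takes at least $l$ consecutive values. By Vandermonde's
determinant, the coefficients of $h_1,\ldots,h_l$ in these degrees
are algebraically independent over $E$. Their other coefficients
lie in $E$. Now $(\sigma(a),\sigma(a'))$ has transcendence degree
at most $2j<l$ over $E$. So there is an $\alpha$ such that
$E(h_\alpha)$ and $E(\sigma(a),\sigma(a'))$ are algebraically
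independent over $E$.

The point $\sigma(a')$ is algebraic over $E(h_\alpha,\sigma(a))$.
If not, we would get a family of morphisms $\PP^1\to\cZ$ over
$h_\alpha$, parametrized by a curve, with the constant value
$\sigma(a)$ at $0$ and a non-constant value at $\infty$. Let
$\Gamma$ be the smooth projective model of that curve. By the
rigidity lemma, $\PP^1\times\Gamma\dashrightarrow\cZ$ has a point
of indeterminacy on $\{0\}\times\Gamma$. The exceptional curves
which resolve it map to a single fiber of $\cZ\to\PP^m$, and they
yield a rational curve through the generic point $\sigma(a)$. This
is impossible.

By the choice of $\alpha$, it follows that $\sigma(a')$ is
algebraic over $E(\sigma(a))$. The claim holds with
$k_2=k_0(a,J(a),\sigma(a))^{alg}$, because $a'$ is generic over
$k_2$ and the coefficients of $g$ and $x$.

\medskip

Apply Lemma \ref{cut} with $k_1=k_0$ and $s=2b$. By (\ref{gen}), the
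map $\rho$ is defined at $(x',g')$, so that $\sigma'=\rho(x',g')$.
Dropping the primes, we are in the following situation: $g$ is
generic of size $N$ \textit{over $k_2$}, the point $\sigma$ is
generic in $\cZ$ over $k_2$, and it is algebraic over $k_2(t,J)$.

\medskip

\textit{Claim $2$: the point $\sigma$ is rational over $k_2(t,J)$.}

Let $\cS\subset\cA\times\cZ$ be the closure of $(t,J,\sigma)$ over
$k_2$. It is generically \'etale over $\cA$. Choose again
independent generic points $a,a'$, now also over $k_2$. Let $\phi$
be an automorphism of the field of constants which fixes $k_2$,
$g$, $a$, $a'$ and $\sigma(a)$. Then $(t,J,\sigma)$ and
$(t,J,\sigma^\phi)$ are two liftings of the same map $\A^r\to\cA$
to $\cS$. They agree at $a$, where $\cS\to\cA$ is \'etale, so they
are equal. Thus $\phi$ fixes $\sigma(a')$, and $\sigma(a')$ is
rational over $k_2(g,a,a',\sigma(a))$. By the expansion
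(\ref{bern}) in size $N$, this field is purely transcendental over
$$k_2(a,J(a),\sigma(a),a',J(a')),$$
which is the function field of $\cS\times_{k_2}\cA$. So
$k_2(a',J(a'))$ is algebraically closed in it, and the claim
follows.

\medskip

We have obtained a dominant map $\cA\dashrightarrow\cZ$ over
$\PP^m_{k_2}$. The generic fiber of $\cA\dashrightarrow\PP^m$ is
rational. So the geometric generic fiber of $\cZ$ is irreducible
and unirational. As it is not uniruled, it is a point.
\end{proof}

\begin{theorem}\label{rc}
Let $r\geq2$, and let $\cX\subset\PP^n\times\PP^m$ be an
$r$-liftable family over an algebraically closed field of
characteristic zero. Then there is a smooth irreducible
$r$-liftable family $\cY\subset\PP^{n'}\times\PP^m$, with
rationally connected generic fiber over $\PP^m$, which admits a
$\PP^m$-morphism to $\cX$.
\end{theorem}
\begin{proof}
If $m=0$ we take a point of $\cX$. Otherwise, let $\cY$ be a
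projective resolution of the family $\cY_0$ given by Proposition
\ref{minimal}. In view of Proposition \ref{minrc}, it remains to
check that $\cY$ is $r$-liftable. The inverse of the resolution is
given by forms of some bidegree $(e_1,e_2)$. If $N^0$ divides $N$
and $x$ is a lift of size $CN$ of a generic $g$ of size $N$, then
$(x,g)$ is generic in $\cY_0$, so these forms do not all vanish on
it. Thus $\cY$ is $(N,e_1C+e_2)$-liftable for such $N$, and for all
$N$ by Corollary \ref{divide}.
\end{proof}

\section{Deformation of rational points}\label{sec-deform}

In this section $k_0$ is a field of any characteristic. Let
$\cY\subset\PP^n\times\PP^m$ be the closed subscheme defined by a
tuple $F(X,Y)$ of bihomogeneous forms over $k_0$, and let
$\Delta(Y)$ be a non-zero form of positive degree. We assume:
\begin{itemize}
\item[$(*)$] over $\{\Delta\neq0\}$, the scheme $\cY$ is smooth,
with separably rationally connected fibers of dimension $s-1$.
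\end{itemize}
Let $\widehat\cY\subset\A^{n+1}\times\A^{m+1}$ be defined by the
same equations. It is smooth of relative dimension $s$ over
$\A^{m+1}$ wherever $X\neq0$ and $\Delta\neq0$. We denote by $\Jac$
the matrix $\partial F/\partial X$.

\subsection{Rational curves with bounded denominators}
We use Elkik's version of Hensel's lemma \cite[Lemme\,1]{El} in the
following form. It results from her statement because a power of
$\mathfrak h$ lies in her Jacobian ideal, modulo the equations.

\begin{lemma}[Elkik]\label{elkik}
Let $T$ be an affine $k_0$-scheme of finite type. Let $G$ be a
tuple of functions on $\A^l\times T$ whose zero scheme is smooth
over $T$ outside the zero set of an ideal $\mathfrak h$. Given
$c_0$, the following holds for all large $c$. Let $B$ be a
Noetherian $k_0$-algebra, complete with respect to a non-zerodivisor
$\theta$, and let $(v,y)\in(\A^l\times T)(B)$. If
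$\theta^{c_0}\in\mathfrak h(v,y)$ and $G(v,y)\equiv0$ modulo
$\theta^\mu$, with $\mu>2c$, then $G(v',y)=0$ for some $v'\equiv v$
modulo $\theta^{\mu-c}$.
\end{lemma}

For $e\geq1$, let $M_e$ be the scheme of pairs $(\Phi,g)$, where
$\Phi(z)$ is a vector of $n+1$ polynomials of degree at most $e$,
such that $F(\Phi(z),g)=0$. It maps to $\widehat\cY$ by
$(\Phi,g)\mapsto(\Phi(0),g)$, and it is a closed subscheme of an
affine space over $\widehat\cY$. Let $M_0\subset M_1$ be defined by
$\Phi(z)=(1+z)\Phi(0)$; it is isomorphic to $\widehat\cY$. For
$e\geq0$, let $\mathfrak h_e$ be the ideal of the locus where
$M_e\to\widehat\cY$ is not smooth.

\begin{lemma}\label{teeth}
There is an integer $c_0\geq1$ with the following property. Let $O$
be a complete discrete valuation ring containing $k_0$, and let
$\theta$ be a non-zero element of its maximal ideal. Let
$(y,g)\in\widehat\cY(O)$, where $y$ is primitive and $\Delta(g)$
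divides $\theta$. Then there are points
$\Phi_\alpha\in M_{e_\alpha}(O)$ over $(y,g)$, for
$\alpha=1,\ldots,s$, such that $e_\alpha\leq c_0$ and
$\theta^{c_0}\in\mathfrak h_{e_\alpha}(\Phi_\alpha)$, and such that
some $s\times s$ minor of $(\Phi_1'(0),\ldots,\Phi_s'(0))$ divides
$\theta^{c_0}$.
\end{lemma}
\begin{proof}
Suppose that there is a counterexample for every $c_0$, and let
$(O,\theta,y,g)$ be their ultraproduct with respect to a
non-principal ultrafilter. Then $O$ is a henselian valuation ring,
and $\mathfrak p=\bigcap_l\theta^lO$ is a prime ideal. Both
$O_{\mathfrak p}=O[1/\theta]$ and $O/\mathfrak p$ are henselian
valuation rings, and the latter is not a field. Its fraction field
$E$ is therefore large: an irreducible $E$-variety with a smooth
$E$-point has a dense set of $E$-points.

The reduction of $g$ to $E$ satisfies $\Delta\neq0$, and $y$
reduces to an $E$-point $\bar y$ of the fiber of $\cY$. Koll\'ar's
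theorem \cite[Thm.\,1.4 and Rem.\,1.10]{Ko99} states that, over a
large field, every rational point of a smooth proper separably
rationally connected variety lies on a very free curve defined over
that field. Assume that $s>1$, and let $f$ be such a curve, of
degree $e$, with $f(0)=\bar y$. The deformations of $f$ fixing
$\bar y$ form a smooth variety. The derivative at $0$ maps it
smoothly to the tangent space at $\bar y$, as
$H^1(f^*T(-2))=0$. So there are $s-1$ very free deformations over
$E$ whose derivatives form a basis of this space. They give
$E$-points of $M_e$ over the reduction of $(y,g)$, at which
$M_e\to\widehat\cY$ is smooth because the curves are free.

By Hensel's lemma, these points lift to points
$\Phi_1,\ldots,\Phi_{s-1}$ of $M_e(O[1/\theta])$ over $(y,g)$.
Replacing $z$ by $\theta^lz$, we may assume that their coefficients
are in $O$. For any $s\geq1$, put $\Phi_s=(1+z)y$. The ideals
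$\mathfrak h_{e_\alpha}(\Phi_\alpha)$ and the ideal of maximal
minors of $(\Phi'_\alpha(0))$ are not contained in $\mathfrak p$,
so they contain a power of $\theta$. By {\L}o\'s's theorem, the
conclusion of the lemma holds with one fixed constant for
infinitely many of our counterexamples, a contradiction.
\end{proof}

\subsection{Patching}

\begin{theorem}\label{closed}
Assume $(*)$. There is an integer $\nu\geq2$ with the following
property. Let $k$ be an infinite field containing $k_0$, and put
$A=k[[t,u]]$ and $K=k((t,u))$. Let $g\in A^{m+1}$, and let $\theta$
be a non-zero multiple of $\Delta(g)$ in the maximal ideal of $A$.
If $g'\in A^{m+1}$ is congruent to $g$ modulo $\theta^\nu$ and the
fiber $\cY_{g'}$ has a $K$-point, then so does $\cY_g$.
\end{theorem}
\begin{proof}
Let $c_0$ be as in Lemma \ref{teeth}, and let $\mathfrak h$ be the
ideal $(\Delta X_0,\ldots,\Delta X_n)$. Choose $c\geq c_0$ such
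that Lemma \ref{elkik} holds for $\widehat\cY\to\A^{m+1}$ with
$\mathfrak h$, and for $M_e\to\widehat\cY$ with $\mathfrak h_e$
whenever $e\leq c_0$. We also require that $\mathfrak h^c$ lies in
the ideal generated by $F$ and the minors of $\Jac$ of size
$n+1-s$. Put
$$a=2c+1,\qquad\nu=6c+1.$$
Note that $\Delta(g')$ is a unit times $\Delta(g)$.

\medskip

\textit{Step $1$: the teeth.} Let $x'\in A^{n+1}$ be a non-zero
solution of $F(x',g')=0$. Let $S\to\Spec A$ be a non-empty sequence
of blow-ups of closed points which makes the ideal $(x')$
invertible. Denote the exceptional curves by $E_j$, and the local
rings at their generic points by $O_j$. Choose $\ell\in K^\times$
which generates $(x')$ in every $O_j$, and put $y=x'/\ell$. The
entries of $y$ generate a line bundle $\cL\subset K$, which equals
$\cO_S$ at the generic points of the $E_j$.

Lemma \ref{teeth}, applied to $(y,g')$ over the completion of
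$O_j$, gives curves $\Phi_{\alpha j}$. Choose
$\Psi_{\alpha j}\in O_j[z]^{n+1}$, with the same degree bound, such
that $\Psi_{\alpha j}(0)=y$ and
$\Psi_{\alpha j}\equiv\Phi_{\alpha j}$ modulo $\theta^\nu$. By weak
approximation in the $K$-vector space $\ker\Jac(y,g')$, there are
$\tau_1,\ldots,\tau_s\in K^{n+1}$ with
\begin{equation}\label{tau}
\Jac(y,g')\tau_\alpha=0,\qquad
\tau_\alpha\equiv\Psi_{\alpha j}'(0)\mod\theta^\nu O_j
\quad\mbox{for all }j.
\end{equation}
Choose effective divisors $D_\alpha$ on $S$, without exceptional
components, such that
$\cO_S(-D_\alpha)\tau_\alpha\subset\cL^{n+1}$.

All but finitely many closed points $p$ of $E_j$ have the following
properties. The only component of $\mathrm{div}(\theta)$ through
$p$ is $E_j$. The point $p$ lies on no $D_\alpha$, and $\cL=\cO_S$
near $p$. The coefficients of the $\Psi_{\alpha j}$ lie in
$\cO_{S,p}$. In this ring, the congruence in (\ref{tau}) holds,
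$(\Psi_{\alpha j},g')$ satisfies the equations of the relevant
$M_e$ modulo $\theta^\nu$, and
$\theta^{c_0}\in\mathfrak h_e(\Psi_{\alpha j})$.

Each $E_j$ is a projective line over an infinite field. Choose
pairwise disjoint finite sets $P_1,\ldots,P_s$ of rational points
of these lines with the above properties. For
$p\in P_\alpha\cap E_j$, we write $\Psi_p=\Psi_{\alpha j}$ and
$\tau_p=\tau_\alpha$. Let $w_p=0$ be the local equation of an
irreducible curve $W_p$ transversal to $E_j$ at $p$. As $A$ is
henselian, $W_p$ meets the exceptional fiber only at $p$. Put
$W_\alpha=\sum_{p\in P_\alpha}W_p$ and $W=\sum W_\alpha$. We take
the $P_\alpha$ so large that $W_\alpha-D_\alpha$ has positive
degree on every $E_j$.

By \cite[Thm.\,12.1]{Li}, a line bundle on $S$ is determined by its
degrees on the $E_j$, and if these are positive then it is ample
and has no $H^1$. It follows that $V=S\setminus W$ is affine, that
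$\mathrm{Pic}(V)=0$, and that
\begin{equation}\label{vanish}
H^1(S,\cO_S(W_\alpha-D_\alpha))=0.
\end{equation}

\medskip

\textit{Step $2$: the linear problem.} Let $B$ be the $\theta$-adic
completion of $\cO(V)$. For each chosen point $p$, let $B_p$ be the
completed local ring of $S$ at $p$, and let $B_p^\circ$ be the
$\theta$-adic completion of $B_p[1/w_p]$. The last ring is a
discrete valuation ring, to which $B$ and $B_p$ map. For every line
bundle $\cM$ on $S$, there is an exact sequence
\begin{equation}\label{mv}
0\to H^0(S,\cM)\to\cM(B)\times\prod_p\cM(B_p)\to
\prod_p\cM(B_p^\circ)\to H^1(S,\cM)\to0.
\end{equation}
Indeed, on the curve $\theta^l=0$ this is the Mayer--Vietoris
sequence for the points $p$ and their affine complement. One passes
to the limit over $l$ by the theorem on formal functions.

Let $\delta_p\in(B_p^\circ)^{n+1}$ be vectors such that
$\Jac(y,g')\delta_p\equiv0$ modulo $\theta^a$. Over $B_p^\circ$,
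the non-zero elementary divisors of $\Jac(y,g')$ divide $\theta^c$,
and the span of the $\tau_\alpha$ contains $\theta^c$ times its
kernel. So $\theta^c\delta_p$ is congruent modulo $\theta^a$ to a
linear combination of the $\tau_\alpha$. We split the coefficients
of $\tau_\alpha$ by means of (\ref{vanish}) and (\ref{mv}). Since
$W_\alpha$ passes through $p$ only if $p\in P_\alpha$, we obtain
\begin{equation}\label{split}
\theta^c\delta_p\equiv\xi-\xi_p-\frac{\zeta_p}{w_p}\tau_p
\mod\theta^a,
\end{equation}
where $\zeta_p\in B_p$, and where $\xi\in\cL(B)^{n+1}$ and
$\xi_p\in B_p^{n+1}$ are killed by $\Jac(y,g')$.

\medskip

\textit{Step $3$: the iteration.} For each $\mu\geq4c+1$ we will
construct
\begin{itemize}
\item a solution $x\in\cL(B)^{n+1}$ of $F(x,g)=0$, with $x\equiv y$
modulo $\theta^a$,
\item points $(\Phi_p,g)$ of the relevant $M_e(B_p)$, with
$\Phi_p\equiv\Psi_p$ modulo $\theta^a$,
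\item elements $\epsilon_p\in\theta^aB_p$,
\end{itemize}
such that, for every $p$,
\begin{equation}\label{match}
x-\Phi_p(\epsilon_p/w_p)=\theta^\mu\delta_p
\quad\mbox{with }\delta_p\in(B_p^\circ)^{n+1}.
\end{equation}
We may use Lemma \ref{elkik} over $B$, since $\cL$ is trivial on
$V$ and $F$ is homogeneous in $X$.

We have $F(y,g)\equiv0$ modulo $\theta^\nu$. So Lemma \ref{elkik}
gives solutions $x$ over $B$ and $x_p$ over $B_p$ which are
congruent to $y$ modulo $\theta^{5c+1}$. Applied to $\Psi_p+x_p-y$,
it gives $\Phi_p\equiv\Psi_p$ modulo $\theta^{4c+1}$, with
$\Phi_p(0)=x_p$. With $\epsilon_p=0$, this settles the case
$\mu=4c+1$.

Suppose that the data are given for some $\mu$. Both terms on the
left of (\ref{match}) are zeros of $F(\cdot,g)$, and both are
congruent to $y$ modulo $\theta^a$. Taylor's formula gives
$\Jac(y,g')\delta_p\equiv0$ modulo $\theta^a$, so we have a
decomposition (\ref{split}). The vectors $x-\theta^{\mu-c}\xi$ and
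$\Phi_p(0)-\theta^{\mu-c}\xi_p$ are zeros of $F(\cdot,g)$ modulo
$\theta^{\mu-c+a}=\theta^{\mu+c+1}$. By Lemma \ref{elkik}, they are
congruent modulo $\theta^{\mu+1}$ to exact zeros $x^+$ and $x_p^+$.
The same lemma, applied to $\Phi_p+x_p^+-\Phi_p(0)$, gives
$\Phi_p^+\equiv\Phi_p$ modulo $\theta^{\mu-2c}$, with
$\Phi_p^+(0)=x_p^+$. Put
$\epsilon_p^+=\epsilon_p-\theta^{\mu-c}\zeta_p$. Both $\epsilon_p$
and $\epsilon_p^+$ are divisible by $\theta^a$, and
$\Phi_p'(0)\equiv\tau_p$ modulo $\theta^a$. Hence
$$\Phi_p^+(\epsilon_p^+/w_p)-\Phi_p(\epsilon_p/w_p)\equiv
-\theta^{\mu-c}\Big(\xi_p+\frac{\zeta_p}{w_p}\tau_p\Big)
\mod\theta^{\mu+1}.$$
By (\ref{split}), the new data satisfy (\ref{match}) for $\mu+1$.
The congruences modulo $\theta^a$ persist because $\mu-2c\geq a$.

The data converge $\theta$-adically, and in the limit
$x=\Phi_p(\epsilon_p/w_p)$ for every $p$. The right-hand side lies
in $w_p^{-c}B_p^{n+1}$. By (\ref{mv}) for $\cM=\cL(cW)$, the vector
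$x$ comes from $H^0(S,\cL(cW))^{n+1}\subset K^{n+1}$. It is a
non-zero solution of $F(x,g)=0$, since this holds in $B_p^\circ$.
\end{proof}

\section{Zeros of forms}\label{sec-forms}

\subsection{Reduction to a smooth family}

\begin{prop}\label{spread}
For $d\geq1$ and $r\geq2$, there is an integer $M\geq1$ with the
following property. Let $k_0$ be an algebraically closed field in
which $M\neq0$, and let $f$ be a form of degree $d$ in $d^r+1$
variables over a field $K\supset k_0$. Then there are an
$r$-liftable family $\cY$ and a form $\Delta$ over $k_0$ satisfying
$(*)$, and a point $g\in\PP^m(K)$ with $\Delta(g)\neq0$, such that
$f$ has a non-trivial zero over the function field of $\cY_g$.
\end{prop}
\begin{proof}
Let $T$ be an irreducible closed subset, over $\Qb$, of the affine
space of such forms. Write its function field $L$ as an extension
of $L_0=\Qb(\PP^m)$ of finite degree $q$. Expand the variables and
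the value of the tautological form in a basis of $L$ over $L_0$,
and clear denominators. This gives $q$ forms of a common bidegree
$(d,e)$ on $\PP^{q(d^r+1)-1}\times\PP^m$. The family they define is
$r$-liftable by Proposition \ref{basic}(1). Apply Theorem \ref{rc}
to it, and let $Y$ be the generic fiber of the resulting family
$\cY$. As $Y$ is geometrically integral, $L_0(Y)\otimes_{L_0}L$ is
the function field of $Y_L$. The tautological form has a
non-trivial zero over this field.

Hence there are a form $\Delta$ such that $(*)$ holds, a dense open
subset $T^\circ\subset T$ with a morphism to $\{\Delta\neq0\}$, and
an open subscheme of $\cY\times_{\PP^m}T^\circ$ which surjects onto
$T^\circ$ and has a $T^\circ$-morphism to the universal
hypersurface. By Noetherian induction, finitely many such $T^\circ$
cover the space of forms over $\Qb$.

These data spread out over $\cO[1/M]$, where $\cO$ is the ring of
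integers of a number field. After enlarging $M$, they keep the
listed properties and the $T^\circ$ still cover the space of forms.
Here we use that separable rational connectedness is open in smooth
proper families \cite[IV.3.11]{Ko96}. Choose a homomorphism
$\cO[1/M]\to k_0$. Then $f$ is a $K$-point of some $T^\circ$, and
we let $g$ be its image in $\PP^m$.

It remains to see that $\cY$ stays $r$-liftable in characteristic
$p$. Extend the given prime of $\cO$ to a valuation ring of $\Qb$,
with residue field $\mathbb F_p^{alg}$. A vector of size $N$ over
the residue field is the reduction of one over the valuation ring.
The latter has a lift of size $CN$ over $\Qb$, which we make
primitive and reduce.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $k$ be a field of level $i\geq0$.
\begin{enumerate}
\item If $k$ has characteristic zero, then $k((t,u))$ is $C_{i+2}$.
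So is the fraction field of every excellent henselian local domain
$R$ of dimension two whose residue field is a finite extension of
$k$.
\item For every $d$ there is an integer $p_0(d,i)$, independent of
$k$, with the following property. If $k$ has characteristic
$p>p_0(d,i)$, then every form of degree $d$ in more than $d^{i+2}$
variables over $k((t,u))$ has a non-trivial zero.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $k$ have level $i$ over $k_0$, and put $r=i+2$ and
$K=k((t,u))$. Let $f$ be a form of degree $d$ over $K$, which we
may assume to have exactly $d^r+1$ variables. Let $p_0(d,i)$ be the
integer $M$ of Proposition \ref{spread}, and assume that the
characteristic is zero or larger than $M$. That proposition gives
$\cY$, $\Delta$ and $g$, and we may take $g\in k[[t,u]]^{m+1}$.

Choose $\theta$ and $\nu$ as in Theorem \ref{closed}. As $k$ is
infinite, after a linear change of the coordinates $t,u$ we may
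assume that $u$ does not divide $\theta$. By Weierstrass division,
there is a vector $g'\in k[[u]][t]^{m+1}$ with $g'\equiv g$ modulo
$\theta^\nu$. It is non-zero because $\Delta(g')\neq0$. The
subfield $k((u))(t)$ of $K$ has level $r$ over $k_0$. So $\cY_{g'}$
has a $K$-point by Proposition \ref{basic}(2), and $\cY_g$ has one
by Theorem \ref{closed}. Now $\cY_g$ is smooth and has a rational
map to the projective hypersurface $f=0$. By the lemma of Lang and
Nishimura \cite{Ni}, this hypersurface has a $K$-point. We have
proved (2) and the first assertion of (1).

Let $R$ be as in (1). Its completion $\widehat R$ is a domain,
because $R$ is excellent and henselian, and it is a finite
extension of $k[[t,u]]$ by Cohen's structure theorem. So the
fraction field of $\widehat R$ is $C_{i+2}$ by \cite{La,Na}. By
Artin approximation for excellent henselian rings \cite{Po}, a form
over $R$ which has a non-trivial zero in $\widehat R$ has one in
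$R$.
\end{proof}

\begin{cor}
Let $X$ be a normal variety of dimension $n$ over an algebraically
closed field of characteristic zero, and let $x\in X$ be a point of
codimension two. Then the fraction field of $\widehat\cO_{X,x}$ is
$C_n$.
\end{cor}
\begin{proof}
The residue field at $x$ is finite over a field of level $n-2$.
\end{proof}

\begin{remark}
The bound $d^{i+2}$ is sharp for every $d$. If a form $f$ of degree
$d$ has no non-trivial zero over $E$, then the form
$\sum_{0\leq j<d}z^jf(X^{(j)})$, in $d$ disjoint sets of variables,
has none over $E((z))$. Starting from $X^d$, we get a form in
$d^{i+2}$ variables over $k[t,u]$ which has no non-trivial zero
over $k((t))((u))$, and hence none over its subfield $k((t,u))$.
\end{remark}

\end{document}
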